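\documentclass[sn-mathphys-num]{sn-jnl}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\Lm{\mathcal{L}_m}
\def\t{\tilde}
\def\ve{\varepsilon}
\def\cN{\mathcal{N}}
\def\cG{\mathcal{G}}
\def\cS{\mathcal{S}}
\def\cM{\mathcal{M}}

\begin{document}

\title[Stable naked singularities in Entangled Relativity]{Stable formation of naked singularities in Entangled Relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abstract{
Naked singularities have recently been found in Entangled Relativity, in special spacetimes that are sourced by null dust and are not asymptotically flat.
We prove that they also form from an open set of smooth, asymptotically flat, spherically symmetric initial data, with matter that obeys its exact field equation and the dominant energy condition.
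The matter is the $SU(2)$ sigma model.
The curvature diverges at the centre, no sphere of symmetry is ever trapped, and future null infinity is incomplete.
The effective Newton constant stays positive although the matter Lagrangian changes sign, and it tends to zero logarithmically at the singularity.
The central scalar curvature follows the universal law $R\sim 36/(\Delta^2|\ln\Delta|)$, where $\Delta$ is the remaining proper time.
The proof covers every value of the dilaton coupling.
In particular, it gives stable naked singularities from smooth data for the weakly coupled sigma model in General Relativity, for which only numerical evidence appears to have been available.
}

\keywords{Naked singularity, cosmic censorship, Entangled Relativity, dilaton theories, wave maps}

\maketitle

\section{Introduction}

Entangled Relativity couples matter to curvature through the ratio $\Lm^2/R$ instead of a sum \cite{LMC}.
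It therefore contains no gravitational coupling constant.
That role passes to the field $\vartheta=-\Lm/R$, with $8\pi G_{\rm eff}=1/\vartheta$.
This field is unsourced whenever $\Lm=T$ on-shell, which explains why the theory is so often close to General Relativity.\\

The definition of $\vartheta$ does not fix its sign.
Minazzoli and Santos suggested that a change of sign of $\Lm$ at high energy might make gravity repulsive and prevent singularities \cite{MS}.
Minazzoli and Wavasseur then showed that singularities do occur, and can be naked, by immersing the Mineur--Vaidya collapse in a Melvin field \cite{MW}.
Their examples leave three questions open.
The collapsing radiation is treated in geometric optics, a limitation that they point out themselves.
The spacetimes are not asymptotically flat, so they lie outside the setting of weak cosmic censorship.
Finally, they form a special family, whereas censorship is a statement about generic data.\\

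The present paper addresses all three points within spherical symmetry.
We take the $SU(2)$ sigma model as matter and show that a whole open set of smooth, asymptotically flat data collapses to a globally naked singularity.
We first prove this for an arbitrary dilaton coupling (Theorem~\ref{thm:main}), which includes General Relativity.
We then specialize to Entangled Relativity and obtain the exact asymptotic behaviour of $\vartheta$ and $R$ (Theorem~\ref{thm:ER}).
Apart from textbook results, the only external input is the known mode stability of one solution in flat spacetime.
Earlier work on naked singularities is compared with ours in Sec.~\ref{sec:disc}.

\section{Sigma-model fields collapse in all Einstein--dilaton theories}

Let $\Pi$ take values in the unit sphere $S^3\subset\mathbb R^4$. We consider
\be\label{eq:action}
S=\int d^4x\sqrt{-\t g}\left[\t R-2(\partial\varphi)^2-2\ve\,|\partial\Pi|^2\right],\qquad \ve:=\tfrac12 f_\pi^2\,e^{2\alpha\varphi},
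\ee
where $|\partial\Pi|^2=\t g^{\mu\nu}\partial_\mu\Pi\cdot\partial_\nu\Pi$ and $f_\pi>0$ is a constant.
The field $\ve$ measures how strongly $\Pi$ gravitates.
General Relativity is the case $\alpha=0$ with constant $\varphi$.
Entangled Relativity is the case $\alpha=1/(2\sqrt3)$, as shown in Sec.~\ref{sec:ER}.
A Maxwell term can be added to Eq.~(\ref{eq:action}) without affecting what follows, since the Maxwell field can consistently be set to zero.

Spherical symmetry means that $\t g$ and $\varphi$ are invariant under rotations and that $\Pi=(\cos F,\sin F\,\hat{\mathbf n})$, where $\hat{\mathbf n}$ is the radial unit vector and $F=0$ at the centre.
With $r$ the area radius, one has $|\partial\Pi|^2=(\partial F)^2+2\sin^2F/r^2$, and the field equations are
\be\label{eq:field}
\begin{gathered}
\t R_{\mu\nu}=2\partial_\mu\varphi\,\partial_\nu\varphi+2\ve\,\partial_\mu\Pi\cdot\partial_\nu\Pi,\\
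\t\Box\varphi=\alpha\ve|\partial\Pi|^2,\qquad
\t\nabla^\mu(\ve\,\partial_\mu F)=\ve\,\frac{\sin 2F}{r^2}.
\end{gathered}
\ee

\subsection{The Turok--Spergel solution}

In Minkowski spacetime with constant $\varphi$, the last equation has the self-similar solution $F=2\arctan[r/(u_*-t)]$ \cite{Shatah,TS}.
In terms of the retarded time $u=t-r$, it continues up to the future light cone of its singular point as
\be\label{eq:F0}
F=F_0\!\left(\frac{r}{u_*-u}\right),\qquad F_0(x)=\frac\pi2+2\arctan(2x-1).
\ee
The past light cone of the singular point is $x=1/2$. We shall use the following published result.\\

\noindent\textbf{Mode stability} (\cite{CDX,CDG}; see also \cite[Theorem 3.1]{Don24}).
\textit{If $s\in\mathbb C$ and a non-zero $\hat\xi\in C^\infty[0,1]$ satisfy
\be\label{eq:mode}
(1-\rho^2)\hat\xi''+\left[\frac2\rho-2(s+1)\rho\right]\hat\xi'-\left[s(s+1)+\frac{2(1-6\rho^2+\rho^4)}{\rho^2(1+\rho^2)^2}\right]\hat\xi=0,
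\ee
then $\operatorname{Re}s<0$ or $s=1$.}

\subsection{Collapse in the presence of gravity}

We use Bondi coordinates in which $u$ is the proper time at the centre:
\be\label{eq:bondi}
d\t s^2=-ab\,du^2-2a\,du\,dr+r^2d\Omega^2,\qquad a=b=1\ \text{ at } r=0 .
\ee
The mass function $m$ is defined by $1-2m/r=b/a$.
The derivative along ingoing light rays is $D:=\partial_u-\frac12b\,\partial_r$.
With $P:=rD\varphi$ and $Q:=rDF$, the $rr$ and angular Einstein equations and the two wave equations read
\begin{align}
a_r&=a\,r\,(\varphi_r^2+\ve F_r^2),\qquad (rb)_r=a\,(1-2\ve\sin^2F),\label{eq:ab}\\
P_r&=\tfrac12b\,\varphi_r+\alpha\ve\,QF_r-\alpha\ve\,a\,\frac{\sin^2F}{r},\label{eq:P}\\
Q_r&=\tfrac12b\,F_r-a\,\frac{\sin2F}{2r}-\alpha\,(PF_r+Q\varphi_r).\label{eq:Q}
\end{align}
The free data are $\varphi$ and $F$ on the outgoing cone $u=0$.
The equations are invariant under dilations of $(u,r)$, which we use to set $F_r(0,0)=2$.
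A subscript $c$ denotes the value at the centre, and $A\sim B$ means $A/B\to1$.

\begin{thm}\label{thm:main}
Let $\alpha\in\mathbb R$ and $X=600$, and let $\delta>0$ be small enough, depending on $\alpha$.
Consider smooth data on $u=0$ with $F(0)=0$, $F_r(0)=2$ and
\begin{gather}
\|F-F_0\|_{C^5[0,X]}+\|\varphi_r\|_{C^3[0,X]}+\ve_c<\delta,\label{eq:data1}\\
\sup_{r\ge X}\left[\ve+r^4(\varphi_r^2+\ve F_r^2)+r^2\ve\sin^2F\right]<\delta.\label{eq:data2}
\end{gather}
\begin{enumerate}
\item[(i)] The maximal globally hyperbolic development is smooth and is the region $0\le u<u_*$, $r\ge0$, for some finite $u_*$. Each cone of constant $u$ is asymptotically flat, with finite Bondi mass. Moreover $0\le 2m/r\le C\delta$ everywhere, with $C=C(\alpha)$.
\item[(ii)] The scalar curvature at the centre tends to $+\infty$ as $u\to u_*$.
\item[(iii)] All the cones $u<u_*$ reach infinity before a common finite Bondi time, and future null infinity is incomplete.
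\item[(iv)] If $\alpha\ne0$, then $\ve_c\sim\left(4\alpha^2|\ln(u_*-u)|\right)^{-1}$ as $u\to u_*$.
\end{enumerate}
\end{thm}

Incompleteness is meant in the standard sense \cite{Ch99b,RSR}: ingoing null geodesics that leave the initial cone at arbitrarily large radii, with tangents parallel along that cone, have uniformly bounded affine length.

The hypotheses are strict inequalities.
Once the dilation is undone, they define an open set of data for the topology of local $C^\infty$ convergence together with uniform convergence of $\varphi$, $r^2\varphi_r$, $rF$ and $r^2F_r$ at large $r$.
To see that the set is not empty, take $F=F_0$ on $[0,X]$, continue it smoothly to $F=0$ for $r\ge X+1$, and take $\varphi$ constant with $\ve$ small enough.
For $\alpha\neq0$ this is possible for \emph{every} $f_\pi$, by the choice of $\varphi$.
For $\alpha=0$ it requires $f_\pi$ to be small.

\subsection{Reduction to transport equations}

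For a scalar field, Christodoulou used $(r\varphi)_r$ to turn the wave equation into a transport equation \cite{Ch86}.
We extend this device to $F$. Let $\Theta:=r\partial_r$ and
\be
f:=F/r,\qquad \psi:=\varphi_r,\qquad H:=(\Theta+2)(\Theta+3)f,\qquad K:=(\Theta+2)\psi .
\ee
We shall often use $\partial_r\Theta=(\Theta+1)\partial_r$ and $\Theta\,r=r\,(\Theta+1)$.

Fix an interval $[0,\ell]$ and write $\|\cdot\|_k$ for the $C^k$ norm.
Let $A^k_j$ be the Banach algebra of functions $w$ such that $\Theta^iw\in C^k$ for all $i\le j$.
For $n>0$, the operator $\Theta+n:A^k_{j+1}\to A^k_j$ is an isomorphism, with inverse $w\mapsto\int_0^1s^{n-1}w(sr)\,ds$.
Since $\partial_r(rw)=(\Theta+1)w$, multiplication by $r$ maps $A^k_1$ into $C^{k+1}$.

All the fields on a cone can be recovered from $(H,K,\ve_c)\in C^k\times C^k\times\mathbb R$.
First, $f$ and $\sigma:=\sin F/r$ belong to $A^k_2$, while $\psi$ and $F_r=(\Theta+1)f$ belong to $A^k_1$.
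Writing $a=1+r^2a_1$ and $b=1+r^2b_1$, Eq.~(\ref{eq:ab}) gives
\be
\begin{gathered}
\ve=\ve_c\exp\left[2\alpha r(\Theta+1)^{-1}\psi\right],\qquad
\ln a=r^2(\Theta+2)^{-1}(\psi^2+\ve F_r^2),\\
b_1=(\Theta+3)^{-1}(a_1-2a\ve\sigma^2).
\end{gathered}
\ee
Hence $\ve,a_1\in A_2^k$, $b_1\in A^k_3$ and $b_r=r(\Theta+2)b_1\in A_2^k$.
Next, Eqs.~(\ref{eq:P})--(\ref{eq:Q}) with $P(0)=Q(0)=0$ are linear ordinary differential equations with $C^k$ coefficients.
They determine $p:=P/r$ and $q:=Q/r$, and $(p,q)=(\Theta+1)^{-1}(P_r,Q_r)$ belongs to $A^k_1$.

Now substitute $\varphi_u=\frac12b\psi+p$ and $F_u=\frac12bF_r+q$. Using $(\Theta+2)F_r-2f=r(\Theta+4)f_r$, one finds
\begin{align}
(\Theta+1)\varphi_u&=\tfrac12bK+r\left[\tfrac12b_r\psi+\alpha\ve(qF_r-a\sigma^2)\right],\label{eq:phiu}\\
(\Theta+2)f_u&=\tfrac12b(\Theta+4)f_r+\frac{bf-a\sigma\cos F}{r}+\tfrac12b_rF_r-\alpha(pF_r+q\psi).\label{eq:fu}
\end{align}
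The quotient in Eq.~(\ref{eq:fu}) equals $rf^3\chi(rf)+r(b_1f-a_1\sigma\cos F)$, where $\chi(z):=(2z-\sin2z)/(2z^3)$ is entire.
Apply $\Theta+3$ to Eq.~(\ref{eq:fu}). Apply $\partial_r$ to Eq.~(\ref{eq:phiu}), and also evaluate it at $r=0$. This gives
\be\label{eq:system}
DH=\cN(H)+\cG_H,\qquad DK=\cG_K,\qquad \frac{d\varphi_c}{du}=\tfrac12K_c,
\ee
with
\begin{align}
\cN(H)&:=r\,(\Theta+4)\left[f^3\chi(rf)\right],\\
\cG_H&:=\tfrac12b_r\,\Theta(\Theta+3)f\nonumber\\
&\qquad+(\Theta+3)\left[r(b_1f-a_1\sigma\cos F)+\tfrac12b_rF_r-\alpha(pF_r+q\psi)\right],\\
\cG_K&:=\tfrac12b_rK+(\Theta+1)\left[\tfrac12b_r\psi+\alpha\ve(qF_r-a\sigma^2)\right].
\end{align}
The steps can be reversed.
Indeed, Eq.~(\ref{eq:system}) implies $(\Theta+1)(D\varphi-p)=(\Theta+1)(DF-q)=0$, so it is equivalent to Eqs.~(\ref{eq:ab})--(\ref{eq:Q}).

\begin{lem}\label{lem:maps}
For each $k\ge0$, the quantities $b,\cN\in C^{k+1}$ and $\cG_H,\cG_K\in C^k$ depend smoothly on $(H,K,\ve_c)\in C^k\times C^k\times\mathbb R$, with derivatives that are bounded on bounded sets.
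On such sets, with $\kappa_k:=|\ve_c|+\|K\|_k$,
\be\label{eq:small}
\|b-1\|_{k+1}+\|\cG_H\|_k\le C\kappa_k,\qquad \|\cG_K-\alpha\ve_c\,\cS(H)\|_k\le C\kappa_k^2 .
\ee
Here $\cS(H)$ is $(\Theta+1)(qF_r-\sigma^2)$ evaluated at $K=0$, $\ve_c=0$.
\end{lem}

\begin{proof}
The three square brackets in the definitions of $\cN$, $\cG_H$ and $\cG_K$ lie in $A_2^k$, $A_1^k$ and $A_1^k$ respectively.
They are built from bounded linear maps, products, entire functions and the solution of a linear differential equation.
Each of these operations is smooth, with derivatives bounded on bounded sets.
At $K=0$, $\ve_c=0$, the quantities $\ve$, $\psi$, $a_1$, $b_1$ and $p$ vanish.
Taylor's formula in $(K,\ve_c)$ then gives Eq.~(\ref{eq:small}).
\end{proof}

\begin{lem}\label{lem:local}
Let $\gamma$ be the ingoing ray issued from $(0,r_0)$.
Smooth data on $[0,r_0]$ have a unique smooth solution on a region $0\le u<u_1$, $0\le r\le\gamma(u)$.
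It continues beyond $u_1$ if $H$ and $K$ stay bounded and $\gamma$ stays in a compact subset of $(0,\infty)$.
It satisfies all of Eq.~(\ref{eq:field}), and it is smooth at the centre.
\end{lem}

\begin{proof}
Extend the data to $[0,r_0+1]$.
In the operator $D$, multiply $b$ by a cutoff that equals $1$ near $[0,r_0]$ and $0$ near $r_0+1$.
The coefficients at radius $r$ depend only on the fields on $[0,r]$, so this changes nothing below $\gamma$ for a short time.
Since $b=1$ at the centre, past-directed characteristics stay in the interval.
Iterate Eq.~(\ref{eq:system}), with $b$ and the right-hand sides taken from the previous iterate.
By Lemma~\ref{lem:maps}, the iterates are bounded in $C^1$ and contract in $C^0$ for a short time.
The same difference estimate gives uniqueness.
By the Leibniz rule, the $k$-th derivatives of $(H,K)$ obey a linear inequality along characteristics, with coefficients controlled by the $C^{k-1}$ norm.
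Induction on $k\geq1$ gives smoothness and the continuation criterion.

The Bianchi identity yields the remaining Einstein equations in the usual way \cite{Ch86}.
Its $r$ component gives the $ur$ equation.
Its $u$ component shows that $r^2/a$ times the residual of the $uu$ equation is independent of $r$, and this product vanishes at $r=0$.

It remains to check the centre.
The Taylor series in $r$ of a solution is fixed by the two functions $\varphi(u,0)$ and $F_r(u,0)$.
Indeed, these give $H_c$ and $K_c$, Eq.~(\ref{eq:system}) can be solved for $H_r$ and $K_r$, and the $j$-jets of its coefficients at $r=0$ depend only on the $j$-jets of $H$ and $K$.
Define $v$ by $Dv=0$, with $v=u$ at the centre.
In the coordinates $(v,-r)$, the metric again has the form (\ref{eq:bondi}), and $(\varphi,-F)$ solves the same equations with the same two central functions.
Therefore, to infinite order at the centre, exchanging $u$ and $v$ reverses $r$ and $F$ and preserves $\varphi$ and $\t g_{uv}$.
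By Whitney's theorem \cite{Whitney}, $\varphi$, $\t g_{uv}$, $r/(v-u)$ and $F/(v-u)$ are smooth functions of $v+u$ and $(v-u)^2$.
There is no conical defect because $a=b$ at $r=0$.
Hence $\t g$, $\varphi$ and $\Pi$ are smooth in Cartesian coordinates.
\end{proof}

\section{Naked singularities in Einstein--dilaton theories}\label{sec:proof}

This section proves Theorem~\ref{thm:main}. We follow the collapse with the variables
\be
\lambda(u):=\frac{2}{F_r(u,0)},\qquad x:=\frac r\lambda,\qquad \tau:=\int_0^u\frac{du'}{\lambda(u')},\qquad \beta:=-\frac{d\lambda}{du}=:1+\mu .
\ee
In Secs.~\ref{sec:lin} and \ref{sec:inner}, $H$ and $K$ stand for $\lambda H$ and $\lambda K$ as functions of $(\tau,x)$.
There, $\Theta=x\partial_x$ and all norms are taken on $[0,X]$.
With $V:=\beta x-b/2$, scale invariance turns Eq.~(\ref{eq:system}) into
\be\label{eq:resc}
\begin{gathered}
H_\tau+VH_x+\beta H=\cN(H)+\cG_H,\qquad K_\tau+VK_x+\beta K=\cG_K,\\
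\frac{d\ve_c}{d\tau}=\alpha K_c\,\ve_c .
\end{gathered}
\ee
The choice of $\lambda$ means that $H_c=12$ at all times.
The solution (\ref{eq:F0}) corresponds to $K=0$, $\ve_c=0$, $\beta=1$ and a stationary profile $H_0$, which satisfies $(x-\frac12)H_0'+H_0=\cN(H_0)$.

\subsection{Linear perturbations}\label{sec:lin}

The linearization of the flat equation at $\beta=1$ is $w_\tau=Lw$, with
\be
Lw:=-(x-\tfrac12)w_x-w+\cN'(H_0)w .
\ee
Varying $u_*$ in Eq.~(\ref{eq:F0}) shows that $E:=(\Theta+1)H_0$ satisfies $LE=E$. Note that $E(0)=12$.
The next lemma adapts to null cones the semigroup method developed for flat spacetime in \cite{Don11,DSA}.

\begin{lem}\label{lem:lin}
The operator $L$ generates a strongly continuous semigroup on $C^1[0,X]$.
There are constants $C$ and $\nu\in(0,\frac14]$ such that
$\operatorname{dist}_{C^1}(e^{\tau L}w,\mathbb RE)\le Ce^{-\nu\tau}\|w\|_1$ for all $w$ and all $\tau\geq0$.
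\end{lem}

\begin{proof}
Without its last term, $L$ generates $w\mapsto e^{-\tau}w(\frac12+e^{-\tau}(x-\frac12))$, whose norm is at most $e^{-\tau}$.
The last term maps $C^1$ into $C^2$ by Lemma~\ref{lem:maps}, so it is compact on $C^1$.
Hence $e^{\tau L}$ has essential growth bound at most $-1$.
It follows that the spectrum in $\operatorname{Re}s\ge0$ consists of finitely many eigenvalues of finite multiplicity, and that $e^{\tau L}$ decays exponentially on the complementary spectral subspace \cite[Secs.~IV.2 and V.3]{EN}.
We must show that the only such eigenvalue is $1$, and that it is algebraically simple.

Let $Lw=sw$ with $\operatorname{Re}s\ge0$, and set $\xi:=x(\Theta+2)^{-1}(\Theta+3)^{-1}w\in C^2[0,X]$.
Then $e^{s\tau}\xi$ solves the linearized equation for $F$, that is,
\be\label{eq:Ms}
\cM_s\xi:=(\Theta+2)\xi'-2(\Theta+1)(\Theta+s)\xi-\frac{2\cos2F_0}{x}\,\xi=0 .
\ee
The coefficient of $\xi''$ is $x(1-2x)$.
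The Frobenius exponents are $1$ and $-2$ at $x=0$, and $0$ and $1-s$ at $x=\frac12$.
Since $\operatorname{Re}(1-s)\le1$, a solution that is $C^2$ up to $x=\frac12$ from one side is analytic there from that side.
For the same reason, it vanishes on that side if $\xi(\frac12)=\xi'(\frac12)=0$.
Thus $\xi$ is smooth on $[0,\frac12]$ and is determined by its restriction to this interval.

The function $\hat\xi(\rho):=(1+\rho)^{-s}\xi(\rho/(1+\rho))$ describes the same mode in terms of $\rho=r/(u_*-t)$, and it solves Eq.~(\ref{eq:mode}).
By mode stability, $w=0$ unless $s=1$.
For $s=1$, the exponents at $x=0$ leave only the multiples of $\xi_1:=xF_0'$, which corresponds to $E$.

Finally, suppose that $(L-1)w=E$.
Then $e^\tau(\xi+\tau\xi_1)$ solves the linearized equation, so that $\cM_1\xi=2(x\xi_1)'$.
The derivative terms of $x\cM_1\xi$ are $[x^2(1-2x)\xi']'$.
Multiply by $x\xi_1$, integrate over $[0,\frac12]$ and use $\cM_1\xi_1=0$.
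The left-hand side gives $0$.
The right-hand side gives $(x\xi_1)^2|_{x=1/2}=1$, which is a contradiction.
\end{proof}

\subsection{Inner region}\label{sec:inner}

The dilaton is sourced at every scale of the collapse.
The main danger is that it drifts so as to increase $\ve_c$, which would take the solution out of the weakly coupled regime.
We show that it drifts the other way, for either sign of $\alpha$. Set
\be
w:=H-H_0,\qquad \kappa:=\ve_c+\|K\|_2,\qquad \zeta(\tau):=\delta e^{-\nu\tau/2}+\ve_c(\tau).
\ee
Constants $C$ may depend on $\alpha$, but not on $\delta$ or on the data.

\begin{prop}\label{prop:inner}
As long as the solution exists on $x\le X$, one has
\be\label{eq:inner}
\|w\|_2+\kappa+|\mu|\le C\zeta\le C\delta,\qquad
K_c=-4\alpha\ve_c+O\!\left(\delta e^{-\nu\tau/2}+\ve_c^2\right).
\ee
\end{prop}

\begin{proof}
By Eq.~(\ref{eq:data1}), $\|w\|_2+\kappa\le C\delta$ at $\tau=0$.
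We assume that $\|w\|_2+\kappa\le\eta$ on some time interval, with $\eta$ small and $\delta\ll\eta$, and we improve this bound.
The equation for $w$ is
\be\label{eq:w}
w_\tau+Vw_x+\beta w=-\mu E+\tfrac12(b-1)H_0'+\cN(H_0+w)-\cN(H_0)+\cG_H .
\ee
Since $w(\tau,0)=0$, its value at $x=0$ gives $12\mu=\frac12w_x(\tau,0)+\cG_H(0)$. Hence
\be\label{eq:mu}
|\mu|\le C(\|w\|_1+\kappa).
\ee

\textit{Transport estimate.}
We have $V=x-\frac12+O(\eta)$ in $C^2$.
In particular $V(0)<0<V(X)$, so past-directed characteristics stay in $[0,X]$.
Suppose that $z_\tau+Vz_x+\beta z=h$, with $\|h\|_j\le h_0(\tau)+C\eta\|z\|_j$ for some $j\le2$.
Along characteristics, $z$, $z_x$ and $z_{xx}$ are damped at the rates $\beta$, $\beta+V_x$ and $\beta+2V_x$, all larger than $3/4$.
The only other term, $V_{xx}z_x$, is $O(\eta)\|z\|_1$.
Gr\"onwall's inequality gives
\be\label{eq:T}
\|z(\tau)\|_j\le e^{-\tau/2}\|z(0)\|_j+\int_0^\tau e^{-(\tau-\tau')/2}h_0(\tau')\,d\tau' .
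\ee
Moreover $|d\ve_c/d\tau|\le C\eta\,\ve_c$. For small $\eta$, this implies
\be\label{eq:slow}
\zeta(\tau')\le e^{\nu(\tau-\tau')/2}\,\zeta(\tau)\qquad(\tau'\le\tau).
\ee

\textit{The dilaton.}
By Eq.~(\ref{eq:small}), $\|\cG_K\|_2\le C\ve_c+C\eta\|K\|_2$.
Eqs.~(\ref{eq:T}) and (\ref{eq:slow}) then give $\kappa\le C\zeta$.

\textit{The sigma field.}
Write Eq.~(\ref{eq:w}) as $w_\tau=Lw-\mu E+\mathcal R$, where
\[
\mathcal R=-\mu(\Theta+1)w+\tfrac12(b-1)H_x+\left[\cN(H_0+w)-\cN(H_0)-\cN'(H_0)w\right]+\cG_H .
\]
Lemma~\ref{lem:maps} and Eq.~(\ref{eq:mu}) give $\|\mathcal R\|_1\le C(\eta\|w\|_2+\kappa)$.
Because $w$ vanishes at $x=0$ and $E$ does not, $\|w\|_1\le C\operatorname{dist}_{C^1}(w,\mathbb RE)$.
In Duhamel's formula, the term $\mu E$ contributes only a multiple of $E$.
Let $\Lambda$ be the supremum of $\|w\|_2/\zeta$ on the time interval.
Lemma~\ref{lem:lin} and Eq.~(\ref{eq:slow}) give
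\be
\|w\|_1\le C\delta e^{-\nu\tau}+C(1+\eta\Lambda)\int_0^\tau e^{-\nu(\tau-\tau')}\zeta(\tau')\,d\tau'\le C(1+\eta\Lambda)\,\zeta .
\ee
Since $\cN$ gains one derivative, the right-hand side of Eq.~(\ref{eq:w}) is bounded in $C^2$ by $C(\|w\|_1+\kappa)$.
Eq.~(\ref{eq:T}) with $j=2$ therefore gives $\Lambda\le C(1+\eta\Lambda)$.
Hence $\Lambda\le C$, and $\|w\|_2+\kappa+|\mu|\le C\zeta$.

\textit{The drift of the coupling.}
Define the smooth function
\[
K_*(x):=\frac1{x-\frac12}\int_{1/2}^x\cS(H_0)\,dx',
\]
which solves $(x-\frac12)K_*'+K_*=\cS(H_0)$.
For the flat solution, $q=(x-\frac12)F_0'$, $\sigma(\frac12)=2$ and $\cS(H_0)=[x(qF_0'-\sigma^2)]'$. Therefore
\be
K_*(0)=2\left[x(qF_0'-\sigma^2)\right]_{x=1/2}=-4 .
\ee
By Eq.~(\ref{eq:small}) and the bounds just proved, $z:=K-\alpha\ve_cK_*$ satisfies
\[
z_\tau+Vz_x+\beta z=\cG_K-\alpha\ve_c\,(VK_*'+\beta K_*)-\alpha^2K_c\,\ve_cK_*=O(\zeta^2)
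\]
in $C^0$.
Eqs.~(\ref{eq:T}) and (\ref{eq:slow}) give $\|z\|_0\le C(\delta e^{-\tau/2}+\zeta^2)$.
At $x=0$, this is the second statement in Eq.~(\ref{eq:inner}).

If $\alpha=0$, then $\ve_c$ is constant. Otherwise
\be\label{eq:run}
\frac{d\ln\ve_c}{d\tau}=-4\alpha^2\ve_c+O\!\left(\delta e^{-\nu\tau/2}+\ve_c^2\right).
\ee
For small $\eta$, the right-hand side is at most $C\delta e^{-\nu\tau/2}$.
In both cases $\ve_c\le2\delta$, so $\zeta\le3\delta$ and $\|w\|_2+\kappa\le C\delta<\eta/2$.
The proposition follows by continuity.
\end{proof}

In particular $\frac34\le\beta\le\frac54$, so that $e^{-5\tau/4}\le\lambda\le e^{-3\tau/4}$.

\subsection{Outer region}

We return to the unscaled fields and consider $r\ge X\lambda(u)$.
This region is thin in $u$ compared with $r$, a source of smallness that is also exploited in \cite{RSR,Singh}.
View $U=(\varphi,F)$ as a map into the plane with metric $d\varphi^2+\ve\,dF^2$.
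Let $|\cdot|$ and $\bar\nabla$ denote the norm and connection of that metric, and set
\be
Z:=r\,U_r,\qquad Y:=r\,DU=(P,Q),\qquad W:=\ve\sin^2F .
\ee
Then Eqs.~(\ref{eq:ab})--(\ref{eq:Q}) become
\be\label{eq:Y}
\frac{a_r}a=\frac{|Z|^2}r,\qquad (rb)_r=a(1-2W),\qquad \bar\nabla_rY=\frac{bZ-a\operatorname{grad}W}{2r}.
\ee
Using $[D,\partial_r]=\frac12b_r\partial_r$, the last equation gives
\be\label{eq:Z}
\bar\nabla_DZ=-\frac Yr-\frac{a\operatorname{grad}W}{2r}+\frac{b_r}2\,Z .
\ee
Note that $|\operatorname{grad}W|^2\le4W+4\alpha^2W^2\le9W$ when $W$ is small.

By Proposition~\ref{prop:inner}, there is a constant $C_1\ge1$ such that $\sqrt\ve$, $|Y|$ and $|Z|+\sqrt W$ are at most $C_1\sqrt\delta$ on $x\le X$.
There one also has $a\le1+C\delta$. Define
\be
M:=4C_1\sqrt\delta,\qquad \omega:=\min(1,X/r),\qquad y:=\frac{\omega x}X=\min\left(\frac xX,\frac1\lambda\right).
\ee
In the outer region, $y\geq1$.

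\begin{prop}\label{prop:outer}
Take $r_0>X$ in Lemma~\ref{lem:local}. As long as the solution exists, it satisfies
\be\label{eq:outer}
|Z|+\sqrt W\le M\omega,\qquad \sqrt\ve\le M
\ee
in the outer region.
\end{prop}

\begin{proof}
By Eq.~(\ref{eq:data2}), these bounds hold at $u=0$ with $M/4$ in place of $M$.
We assume them up to some time and improve them by a factor of $2$.

Integrate Eq.~(\ref{eq:Y}) outwards from $x=X$, using $\int_{X\lambda}^r\omega\,dr'/r'\le1+\ln y\le4y^{1/4}$.
For small $\delta$, the first two equations give
\be\label{eq:abounds}
\tfrac12\le b\le a\le2y^{1/4},\qquad |rb_r|\le a .
\ee
The third gives $\partial_r|Y|\le3My^{1/4}\omega/r$, and therefore
\be\label{eq:Ybound}
|Y|\le13\,My^{1/2}.
\ee

Now follow an ingoing ray in the outer region, from its starting point on $x=X$ or on $u=0$.
Along it, $r$ decreases and $\omega$ does not decrease.
Since $b/2\le y^{1/4}\le x/X$, one has $d\ln x/d\tau\ge\beta-1/X\ge\frac12$.
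Also $d\ln(1/\lambda)/d\tau\ge\frac12$.
So $y$ grows at least like $e^{\tau/2}$ along the ray.
Since $du/r=\omega\,d\tau/(Xy)$, we obtain
\be\label{eq:key}
\int y^{1/2}\,\frac{du}r\le\frac{4\,\omega}X,
\ee
where $\omega$ is evaluated at the end point.

Eqs.~(\ref{eq:Z}), (\ref{eq:abounds}) and (\ref{eq:Ybound}) give
\[
D|Z|\le16\,\frac{My^{1/2}}r,\qquad D\sqrt W\le\frac{3|Y|}{2r}\le20\,\frac{My^{1/2}}r .
\]
At the starting point, $|Z|+\sqrt W\le M\omega/4$, because $\omega=1$ on $x=X$.
At the end point, therefore,
\[
|Z|+\sqrt W\le\left(\frac14+\frac{144}X\right)M\omega<\frac12M\omega .
\]
Similarly, $|D\varphi|\le|Y|/r$ shows that the variation of $\varphi$ along the ray obeys
\be\label{eq:dphi}
|\varphi_{\rm end}-\varphi_{\rm start}|\le52\,M\omega/X .
\ee
For small $\delta$, this gives $\sqrt\ve\le M/2$.
\end{proof}

\subsection{The singularity and null infinity}

\textit{Global existence.}
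Along the boundary ray $\gamma$, one has $|D\ln r|=b/(2r)\le y^{1/4}/r$.
Eq.~(\ref{eq:key}) then shows that $r_0/2\le\gamma\le r_0$.
Suppose that $\tau$ stays bounded up to the maximal time of existence.
Then $\lambda$ is bounded below, and $H$ and $K$ are bounded in the inner region.

In the outer region, $r$ is bounded below, and $U$, $Z$, $Y$, $a$ and $b$ are bounded.
By Eqs.~(\ref{eq:Y}) and (\ref{eq:Z}), both $DZ$ and $\partial_r(U,Y,a,b)$ are smooth functions of $(r,U,Z,Y,a,b)$.
Hence $Z_r$ obeys a linear equation with bounded coefficients along ingoing rays, and is bounded.
So $H$ and $K$ are bounded there too, which contradicts Lemma~\ref{lem:local}.

Thus $\tau$ ranges over $[0,\infty)$, and the solution exists up to
\be
u_*=\int_0^\infty\lambda\,d\tau<\infty .
\ee
By uniqueness, $u_*$ does not depend on $r_0$.
Letting $r_0\to\infty$ gives the solution for all $r\ge0$, with the same estimates.\\

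\noindent\textit{Mass and asymptotic flatness.}
Eq.~(\ref{eq:Y}) gives $2m_r=2W+(b/a)|Z|^2$, which lies between $0$ and $2M^2\omega^2$.
Hence $0\le2m/r\le2M^2$, and $m$ has a finite limit on each cone.
As $r\to\infty$, one has $a=a_\infty(u)\,[1+O(r^{-2})]$, $\sin F=O(1/r)$ and $\varphi=\varphi_\infty+O(1/r)$.
The constant $\varphi_\infty$ does not depend on $u$, by Eq.~(\ref{eq:dphi}).\\

\noindent\textit{Curvature.}
At the centre, $|\partial\Pi|^2=3F_r^2=12/\lambda^2$.
With $K$ again denoting the rescaled field, the trace of Eq.~(\ref{eq:field}) gives
\be
\t R_c=\lambda^{-2}\left(24\,\ve_c-\tfrac12K_c^2\right).
\ee
Since $|K_c|\le C\delta$, one has $\ve_c\ge\ve_c(0)e^{-C\delta\tau}$.
It follows that $K_c^2\le C\zeta^2\le C\delta\,\ve_c$ for large $\tau$.
Therefore $\t R_c\ge12\,\ve_c/\lambda^2\to\infty$, which proves (ii).

The maximal development is spherically symmetric, and each of its points lies on an outgoing cone issued from the centre.
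The central worldline cannot be continued to $u=u_*$.
Hence the region constructed above is the whole development, which completes the proof of (i).\\

\noindent\textit{Null infinity.}
The Bondi time is $\int a_\infty\,du$. By Eq.~(\ref{eq:abounds}), $a_\infty\le2\lambda^{-1/4}$, so
\be\label{eq:bonditime}
\int_0^{u_*}a_\infty\,du\le2\int_0^\infty\lambda^{3/4}\,d\tau<\infty .
\ee
Next, label the ingoing rays by their initial radius $r_0>X$, and set $J:=\partial r/\partial r_0$ at fixed $u$.
The radial part of the metric is $-2aJ\,du\,dr_0$.
The affine parameter with initial tangent $D$ is therefore $\int aJ\,du/a(0,r_0)$.
These initial tangents are parallel along $u=0$, because $a^{-1}\partial_r$ is geodesic and $\t g(D,a^{-1}\partial_r)=-1$.
Now $D\ln J=-b_r/2$, so Eqs.~(\ref{eq:abounds}) and (\ref{eq:key}) give $J\le2$.
Since $1\le a\le a_\infty$, the affine length is at most twice the integral (\ref{eq:bonditime}), for every $r_0$.
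This proves (iii).\\

\noindent\textit{The coupling at late times.}
For $\alpha\ne0$, Eq.~(\ref{eq:run}) reads
\[
\frac{d}{d\tau}\frac1{\ve_c}=4\alpha^2+O\!\left(\ve_c+\delta e^{-\nu\tau/2}/\ve_c\right).
\]
The last term decays exponentially, by the lower bound on $\ve_c$.
The right-hand side thus exceeds $2\alpha^2$ at late times, so $\ve_c\to0$, and the right-hand side tends to $4\alpha^2$.
By Eq.~(\ref{eq:inner}), $w$ and $\mu$ also tend to zero. Hence
\be\label{eq:asym}
\ve_c\sim\frac1{4\alpha^2\tau},\qquad \lambda\sim u_*-u,\qquad \tau\sim|\ln(u_*-u)| .
\ee
This proves (iv) and ends the proof of Theorem~\ref{thm:main}.\hfill$\square$

\section{Entangled Relativity as a special case}\label{sec:ER}

The action of Entangled Relativity is $-\frac12\int d^4x\sqrt{-g}\,\Lm^2/R$ \cite{LMC}.
Its usual dilaton form is \cite{LMC,MS}
\be\label{eq:ERaction}
S=\int d^4x\sqrt{-g}\left(\tfrac12\vartheta^2R+\vartheta\Lm\right).
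\ee
Besides the matter equation, it gives
\be\label{eq:EReq}
\vartheta R=-\Lm,\qquad \vartheta^2G_{\mu\nu}=\vartheta\,T_{\mu\nu}+(\nabla_\mu\nabla_\nu-g_{\mu\nu}\Box)\,\vartheta^2 .
\ee
We take $\Lm=-\frac12f_\pi^2\,g^{\mu\nu}\partial_\mu\Pi\cdot\partial_\nu\Pi$.
With $\t g=\vartheta^2g$, $\vartheta=e^{-2\alpha\varphi}$ and $\alpha=1/(2\sqrt3)$, Eq.~(\ref{eq:ERaction}) becomes half of Eq.~(\ref{eq:action}), up to a boundary term. One has
\be\label{eq:dict}
\ve=\frac{f_\pi^2}{2\vartheta}=4\pi G_{\rm eff}f_\pi^2,\qquad R=-\frac{\Lm}\vartheta=\vartheta^2\ve\,|\partial\Pi|^2,
\ee
where $|\partial\Pi|^2$ is still computed with $\t g$.

By a solution, we mean a smooth solution of the equations that follow from Eq.~(\ref{eq:ERaction}), with $\vartheta>0$.
Wherever $R\neq0$, these are literally the equations of the original action.
Where $R$ vanishes, so does $\Lm$, and $\vartheta$ provides a smooth extension of their ratio.
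The same convention is needed for the solutions of \cite{MW}, whose Lagrangian vanishes on a hypersurface.

\begin{thm}\label{thm:ER}
For every $f_\pi>0$, the non-empty open set of data of Theorem~\ref{thm:main} gives asymptotically flat solutions of Entangled Relativity with the following properties.
\begin{enumerate}
\item[(i)] The field $\vartheta$ is bounded below by a positive constant. No sphere of symmetry is trapped for $g$, and future null infinity is incomplete for $g$.
\item[(ii)] One has $\Lm<0<R$ throughout the causal past of the central worldline. In the region $r\le X\lambda$, $\Lm$ and $R$ vanish exactly on two hypersurfaces $r/\lambda=\frac12(3\pm\sqrt3)+O(\delta)$. Between them, $\Lm>0>R$.
\item[(iii)] The central worldline has finite proper time for $g$. If $\Delta$ is the proper time that remains along it, then as $\Delta\to0$,
\be\label{eq:law}
\vartheta_c\sim\frac{f_\pi^2}6\,|\ln\Delta|,\qquad R_c\sim\frac{36}{\Delta^2\,|\ln\Delta|}.
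\ee
\end{enumerate}
\end{thm}

\begin{proof}
(i) Since $\ve\le M^2$, one has $\vartheta\ge f_\pi^2/(2M^2)$.
At large $r$, $\vartheta$ tends to a constant with corrections $O(1/r)$, so $g$ is asymptotically flat.
The area radius of $g$ is $r/\vartheta$, and $\partial_r(r/\vartheta)=(1+2\alpha r\varphi_r)/\vartheta$ is positive because $|r\varphi_r|\le M$.
The affine parameters of $g$ and $\t g$ are related by the factor $\vartheta^{-2}$.
By Eq.~(\ref{eq:dphi}), this factor is bounded above and below on the rays with $r_0>X$.
Incompleteness therefore carries over to $g$.

(ii) One has $|\partial\Pi|^2=2\sigma^2-2qF_r/a$. By Proposition~\ref{prop:inner},
\be
\lambda^2|\partial\Pi|^2=\frac{4\,(3-6x+2x^2)}{(1-2x+2x^2)^2}+O(\delta)\qquad\text{in }C^1[0,X].
\ee
The leading term has two simple zeros, at $x=\frac12(3\pm\sqrt3)$, and it is positive for $x\le\frac35$.
Together with Eq.~(\ref{eq:dict}), this gives the signs of $\Lm$ and $R$.
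Finally, $V>0$ at $x=\frac35$, so a future-directed causal curve can cross $x=\frac35$ only outwards.
The causal past of the centre is thus contained in $x\le\frac35$.

(iii) One has $\Delta=\int_\tau^\infty(\lambda/\vartheta_c)\,d\tau'$.
The logarithmic derivative of the integrand is $-\beta+\alpha K_c$, which tends to $-1$.
Hence $\Delta\sim\lambda/\vartheta_c$ and $|\ln\Delta|\sim\tau$.
Eq.~(\ref{eq:asym}) with $\alpha^2=1/12$ gives $\ve_c\sim3/\tau$.
Inserting this in $\vartheta_c=f_\pi^2/(2\ve_c)$ and $R_c=12\,\ve_c\vartheta_c^2/\lambda^2$ gives Eq.~(\ref{eq:law}).
\end{proof}

The curvature law in Eq.~(\ref{eq:law}) depends neither on the data nor on $f_\pi$.
It concerns the region where $\vartheta=-\Lm/R$ holds without any ambiguity.

\section{Discussion on cosmic censorship and repulsive gravity}\label{sec:disc}

Theorem~\ref{thm:ER} tests the scenario of \cite{MS} directly.
Near the singularity, the matter Lagrangian does change sign at arbitrarily high energy.
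However, $R$ changes sign on the same hypersurfaces, and gravity remains attractive.
Gravity does become weaker, since $4\pi G_{\rm eff}f_\pi^2\sim3/|\ln\Delta|$ at the centre.
This does not remove the singularity.
On the contrary, it keeps the collapse too weakly gravitating to form a trapped sphere.\\

The closest earlier work on this matter model is that of Bizo\'n and Wasserman \cite{BW00,BW02}.
They constructed exactly self-similar naked singularities in General Relativity, which are not asymptotically flat.
Numerical studies suggest that the lowest of these solutions is stable at weak coupling \cite{GHM}.
In flat spacetime, the stability of the solution (\ref{eq:F0}) is a theorem \cite{Don11,DSA,CDX}.
We know of no previous proof that this collapse gives stable naked singularities once gravity is included.
Theorem~\ref{thm:main} with $\alpha=0$ provides one.
For $\alpha\neq0$, the logarithmic law (\ref{eq:asym}) shows that the collapse is not exactly self-similar.\\

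Other matter models have been studied in more depth.
Christodoulou constructed naked singularities for a scalar field \cite{Ch94}, and proved that they are unstable under rough perturbations \cite{Ch99a}.
Brans--Dicke analogues are studied in \cite{BLMN}.
Singh and Zheng recently showed that Christodoulou's solutions with small self-similarity parameter are stable in a H\"older class adapted to them \cite{Zheng,SZ}, but those data are not smooth.
The vacuum examples of \cite{RSR} also have limited regularity.
Guo, Had\v zi\'c and Jang obtained smooth examples for a perfect fluid \cite{GHJ}, without proving that they are stable.
Open sets of smooth data that form naked singularities have long been known for dust \cite{Ch84}.
The present result obtains smoothness and stability together for a field that obeys a wave equation, both in General Relativity and in Entangled Relativity.\\

The scope of the result should be kept in mind.
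Stability is proved only under spherically symmetric perturbations.
We do not study extensions across $u=u_*$, nor the zeros of $\Lm$ in the outer region.
The matter is not the Maxwell field of \cite{MW}, and our theorems say nothing about purely electromagnetic collapse.
Lastly, the sigma model already forms singularities in flat spacetime, and some formulations of cosmic censorship exclude such matter for that reason \cite{Wald}.
What fails here, in spherical symmetry, is the formulation that asks only for smooth asymptotically flat data and a Lagrangian matter field obeying the dominant energy condition.

\end{document}
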